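\documentclass{amsart}
\usepackage{amsmath,amssymb}

\swapnumbers
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{maintheorem}[theorem]{Main Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\K}{\mathbb K}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fc}{\mathfrak c}
\newcommand{\cC}{\mathcal C}
\newcommand{\ot}{\otimes}
\newcommand{\ii}{\sqrt{-1}\,}
\newcommand{\Ga}{\Gamma}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Hol}{\mathrm{Hol}}
\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\LB}{\mathcal L\mathit{ieb}}
\newcommand{\DLB}{\mathcal D\widehat{\LB}}
\newcommand{\Assb}{\mathcal A\mathit{ssb}}

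\begin{document}

\title[Quantization of Lie bialgebras by iterated integrals]{A quantization of Lie bialgebras\\ by convergent iterated integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Merkulov and Willwacher proved that finite-dimensional Lie bialgebras have an explicit universal quantization whose weights come from absolutely convergent integrals of smooth forms. We give a short proof of this theorem, with a different formula which is valid in any dimension.

The coproduct is the holonomy of the Knizhnik--Zamolodchikov connection along one path, on which a row of points moves away from a copy of itself. The residues at both ends of the path act by zero, so nothing needs to be regularized. The bialgebra axioms follow from flatness on a hexagon, a rectangle and a half-annulus. An explicit recursion then makes the weights real, or even rational. No associators, braided categories or compactified configuration spaces are used.
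\end{abstract}

\maketitle
\tableofcontents

\section{\bf Introduction}

\subsection{The quantization problem for Lie bialgebras}
Let $\fg$ be a Lie bialgebra. Drinfeld asked \cite{Dr3} whether the standard bialgebra structure of the symmetric algebra $\odot\fg$ can be deformed in the direction of the bracket and the cobracket, by a formula that does not depend on $\fg$. Etingof and Kazhdan proved that it can \cite{EK1,EK2}. Other proofs are due to Enriquez \cite{En2}, Tamarkin \cite{Ta}, \v Severa \cite{Se}, and Pulmann and \v Severa \cite{PS}. Each of them takes a Drinfeld associator as an input.

Merkulov and Willwacher \cite{MW1} obtained an explicit solution for finite-dimensional $\fg$. Their Main Corollary (in \S 6 of that paper) is a morphism of props
\[
\Assb\longrightarrow \DLB{}^{\circlearrowright}.
\]
In other words, they write a product and a coproduct as sums of polydifferential operators indexed by graphs, which may have wheels (directed cycles). The weights are real. They are built from absolutely convergent integrals of smooth forms over two families of compactified configuration spaces in dimension three.

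\subsection{The result}
We prove the following. Universal quantizations are defined in \S\ref{s:def}; they are given by graphs without wheels.

\begin{maintheorem}\label{main}
{\rm (i)} Formulae \eqref{Dx}, \eqref{weights} and \eqref{formula} define a universal quantization $\Assb\to\DLB$ over $\C$. The weight of every graph is a polynomial with rational coefficients in $1/(2\pi\ii)$, $\log 2$, and the absolutely convergent integrals \eqref{weights} of smooth forms over configuration spaces of points on a half-line.

{\rm (ii)} An explicit recursion, which involves no choices, turns it into a universal quantization over $\R$. Its weights are polynomials with rational coefficients in the real and imaginary parts of the same numbers.

{\rm (iii)} There is a universal quantization over $\Q$, hence over every field of characteristic zero.
\end{maintheorem}

Composing (ii) with the map to the wheeled closure gives the theorem of Merkulov and Willwacher. Our weights are not theirs: the formula in (i) is closed, and the real one is obtained from it degree by degree. Their results on Poisson structures and on the intermediate prop of quantizable Lie bialgebras are neither used nor reproved here.

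\subsection{The idea, and earlier work}
The simplest earlier proof known to us is \v Severa's \cite{Se}, and we take its algebraic framework. The Verma module $M=U\fg$ of \cite{EK1} has coinvariant spaces $(M^{\ot n})_\fg$, which are made into coalgebras, and the product is recovered from these as a group law is recovered from its nerve. Lemma \ref{l:t}(a)--(d) and the scheme of Theorem \ref{t:hopf} come from \cite{Se}; see also Li-Bland and \v Severa \cite{LS}.

In \cite{Se} the coalgebra structures come from a braided monoidal category, so the proof rests on Drinfeld's theorem that associators exist \cite{Dr2}. Over $\C$, that theorem is proved by regularizing a divergent holonomy of the Knizhnik--Zamolodchikov (KZ) connection \cite{KZ} and establishing the pentagon and hexagon equations. Drinfeld's passage to smaller fields uses the Grothendieck--Teichm\"uller group.

Our point is that this whole layer can be omitted. Put one copy of $M^{\ot n}$ at real points $x_1<\dots<x_n$ and another at the points $x_j+w$, and let $w$ run up the imaginary axis. The residue of the KZ connection at $w=0$ annihilates the image of the coproduct of $M^{\ot n}$, and the residue at $w=\infty$ vanishes on coinvariants. So the holonomy converges and is itself the deformed coproduct. Its three needed properties are proved by deforming a contour, in the manner of Drinfeld's proof of the pentagon equation. The descent to $\R$ and $\Q$ is done directly on the formula, by linear algebra.

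Apart from the homotopy invariance of flat holonomy, we use only textbook algebra: the Poincar\'e--Birkhoff--Witt and Campbell--Hausdorff theorems, Schur--Weyl duality, the double of a Lie bialgebra, and the quasi-classical limit of a bialgebra.

\subsection{Structure of the paper}
\S 2 recalls the language of graphs, and \S 3 the Verma module and the KZ connection. \S 4 constructs the coproducts and contains the three contour arguments. Part (i) of the Main Theorem is proved in \S 5, and parts (ii) and (iii) in \S 6. A reader who wants only a quantized enveloping algebra over $\C$ can read \S 3, \S 4 and Theorem \ref{t:hopf}.

\subsection{Some notation}
Unless stated otherwise, $\fg$ is an ungraded complex Lie bialgebra of any dimension, with bracket $\mu$ and cobracket $\delta$. We identify $U:=U\fg$ with $\odot\fg$ by symmetrization. The standard coproduct and counit of $U$ and of its tensor powers are $\Delta_0$ and $\varepsilon$. A linear map on $U$ is determined by its values on the generating series $e^a$, $a\in\fg$. Scalars are extended to $\C[[\hbar]]$ when needed, tensor products are then completed, and
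\[
\kappa:=\frac{\hbar}{2\pi\ii}.
\]

\section{\bf Graphs and polydifferential operators}

\subsection{Graph operators}
Let $\LB$ be the prop of Lie bialgebras over $\Q$. Consider directed graphs without wheels that have $n$ numbered white in-vertices, $l$ numbered white out-vertices, and black vertices, each of which is a bracket or a cobracket. Edges may not join two white vertices. Graphs are taken modulo the relations of $\LB$, and the \emph{degree} of a graph is its number of black vertices. Following \cite{MW1,MW2}, we write $\DLB(l,n)$ for the space of series of such graphs, completed by degree.

The \emph{symbol} $\Ga(a_1,\dots,a_n)\in(\odot\fg)^{\ot l}$ of a graph $\Ga$ is obtained by feeding $a_i\in\fg$ to all edges leaving the $i$-th in-vertex, and multiplying in $\odot\fg$ the outputs that arrive at each out-vertex. For an integer $l\times n$ matrix $A$, the \emph{graph operator of type $A$} defined by $\Ga$ is
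\[
e^{a_1}\ot\dots\ot e^{a_n}\longmapsto \Ga(a_1,\dots,a_n)\cdot\bigotimes_{j=1}^l e^{\sum_iA_{ji}a_i},
\]
where the dot is the commutative product. The polydifferential operators of \cite{MW1,MW2} are those for which all $A_{ji}=1$.

We let a series act by weighting each cobracket with $\hbar$. This makes sense, because only finitely many graphs with a given number of cobrackets act nontrivially on a given polynomial.

\begin{lemma}\label{l:comp}
Tensor products and composites of graph operators are graph operators, given by rules with rational coefficients that do not depend on $\fg$. Degrees add, and under composition types multiply.
\end{lemma}

\begin{proof}
Tensor products are clear. The expression $\Ga(a)\cdot\bigotimes_j e^{b_j}$ is the derivative of $\bigotimes_je^{b_j}$, at $b=Aa$, in the directions of the outputs of $\Ga$. A second operator $(\Ga',A')$ sends it to the same derivative of $\Ga'(b)\cdot\bigotimes_ke^{(A'b)_k}$. By the Leibniz rule, each output of $\Ga$ is either glued to an input of $\Ga'$ or becomes an output of the composite. The other inputs of $\Ga'$ receive $b=Aa$. This creates no wheel and no edge between white vertices.
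\end{proof}

The next lemma is known; see Enriquez \cite{En1}.

\begin{lemma}\label{l:faith}
An element of $\LB\ot\C$, or a series of graphs, which acts by zero for every $\fg$ is zero.
\end{lemma}

\begin{proof}
The homogeneous parts of a symbol are, after polarization, actions of elements of $\LB\ot\C$. So it suffices to treat such an element, say with $n$ inputs and $l$ outputs.

By the cocycle relation, a cobracket applied to a Lie word can be moved onto its letters. By induction our element is therefore the image of some $\sum_N\beta_N$, where $\beta_N$ lies in the tensor product over the symmetric group $S_N$ of the space of Lie coalgebra operations $n\to N$ and the space of Lie algebra operations $N\to l$.

Let $\fc$ be the cofree conilpotent Lie coalgebra on an infinite-dimensional space $W$. Let $\fg$ be the free Lie algebra $\Lie(\fc)$, with the cobracket of $\fc$ extended as a $1$-cocycle; it is a Lie bialgebra. Restrict the action of our element to $\fc^{\ot n}$ and project to $\Lie(W)^{\ot l}$. In degree $N$ with respect to $W$, the result is the natural transformation that corresponds to $\beta_N$ under Schur--Weyl duality. If it vanishes, then $\beta_N=0$.
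\end{proof}

\subsection{Universal quantizations}\label{s:def}
By Lemma \ref{l:comp}, if $m$ and $\Delta$ are polydifferential, so are both sides of the associativity, coassociativity and compatibility axioms. These three axioms define the prop $\Assb$.

\begin{definition}
A \emph{universal quantization} over a field $\K$ is a pair $Q=(m,\Delta)$ in $\DLB(1,2)\times\DLB(2,1)$, with coefficients in $\K$, which satisfies the three axioms and whose homogeneous parts $Q_k$ begin as follows: $Q_0$ is the standard structure of $\odot\fg$, and $Q_1$ has symbols $\frac12[a,b]$ and $\frac12\delta(a)$.
\end{definition}

Such a pair is a morphism $\Assb\to\DLB$. For any Lie bialgebra $V$ over $\K$, graded or not, $\sum h^kQ_k$ is then a bialgebra structure on $(\odot V)[[h]]$ that quantizes $V$. By Lemma \ref{l:faith}, the axioms may be checked on our ungraded $\fg$.

\section{\bf The Verma module and the KZ connection}

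\subsection{The operator $t$}
Let $\fd=\fg\oplus\fg^*$ be the double of $\fg$ \cite{Dr1}. Its natural pairing is invariant, and
\[
[\xi,y]=\xi\circ\ad_y-(\xi\ot1)\delta(y)\qquad(\xi\in\fg^*,\ y\in\fg).
\]
Let $M=U\fd\ot_{U\fg^*}\C$. As a $\fg$-module, $M=U$. Induction on the degree of $v\in M$ shows that $\xi v=(\xi\ot1)\rho(v)$, where $\rho:M\to\fg\ot M$ satisfies
\begin{equation}\label{rho}
\rho(1)=0,\qquad \rho(yv)=(\ad_y\ot1+1\ot y)\rho(v)-\delta(y)(1\ot v).
\end{equation}
So if $e_\nu$ is a basis of $\fg$ with coordinate functionals $e^\nu$, almost all $e^\nu$ annihilate any given $v$, and
\[
t=\sum_\nu(e_\nu\ot e^\nu+e^\nu\ot e_\nu)
\]
acts on $M\ot M$. We write $t_{ij}=t_{ji}$ for its action on the factors $i,j$ of a tensor power. In $M^{\ot n}\ot M^{\ot n}$ the factors of the second group are labelled $1',\dots,n'$.

Let $p:M^{\ot n}\to C_n:=M^{\ot n}/\fg M^{\ot n}$ be the projection. We identify $C_n$ with $U^{\ot(n-1)}$ by the usual isomorphism, given on exponentials $g_i=e^{a_i}$ by
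\begin{equation}\label{ident}
p(g_1\ot\dots\ot g_n)=g_1^{-1}g_2\ot\dots\ot g_{n-1}^{-1}g_n.
\end{equation}
Its inverse sends $g_1\ot g_2\ot\cdots$ to $p(1\ot g_1\ot g_1g_2\ot\cdots)$.

\begin{lemma}\label{l:t}
{\rm (a)} The operator $t$ commutes with the diagonal action of $\fd$. Hence the $t_{ij}$ act on $C_n$, and $[t_{12},t_{13}+t_{23}]=0$.

{\rm (b)} $(t_{13}+t_{23})(\Delta_0\ot1)=(\Delta_0\ot1)t$ and $(\varepsilon\ot1)t=0$.

{\rm (c)} $t\Delta_0=0$.

{\rm (d)} $(p\ot p)\sum_{i,j}t_{ij'}=0$ on $M^{\ot n}\ot M^{\ot n}$.

{\rm (e)} $t$ is a graph operator whose type is the identity matrix. Its coefficients are rational, and each of its graphs has exactly one cobracket.
\end{lemma}

\begin{proof}
Part (a) is the invariance of the pairing; the sums in the usual computation are finite on each vector. Since $\fg^*$ annihilates $1\ot1$ and $1\in\C$, the maps $\Delta_0$ and $\varepsilon$ are $\fd$-linear, which gives (b). The $\fd$-linear map $t\Delta_0$ annihilates the generator $1$, which gives (c). In each term of $\sum t_{ij'}$, written through $e_\nu$ and $e^\nu$, the element $e_\nu\in\fg$ acts diagonally on one of the two groups. This gives (d).

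For (e), put $\Pi(a)=\int_0^1e^{s\,\ad_a}\delta(a)\,ds\in\wedge^2\fg$. By \eqref{rho}, both $\rho(e^{sa})$ and $-\Pi(sa)(1\ot e^{sa})$ solve
\[
F'=(\ad_a\ot1+1\ot a)F-\delta(a)(1\ot e^{sa}),\qquad F(0)=0.
\]
So they are equal, and $t(e^a\ot e^b)=(\Pi(a)-\Pi(b))(e^a\ot e^b)$, with products taken in $U$. Finally, the product $ye^a$ in $U$ equals $\frac{\ad_a}{e^{\ad_a}-1}(y)\cdot e^a$ in $\odot\fg$.
\end{proof}

\subsection{Holonomy}\label{s:hol}
On the space of configurations of distinct points $z_1,\dots,z_N\in\C$, consider the KZ form with values in operators on $M^{\ot N}$,
\[
\Omega=\kappa\sum_{i<j}t_{ij}\,\theta_{ij},\qquad\theta_{ij}=d\log(z_i-z_j).
\]
It is closed. Also $\Omega\wedge\Omega=0$, by Lemma \ref{l:t}(a) and the identity $\theta_{12}\wedge\theta_{23}+\theta_{23}\wedge\theta_{13}+\theta_{13}\wedge\theta_{12}=0$. So its holonomy depends only on the homotopy class of a path. Here the holonomy of a form $\alpha=\kappa\sum t_{ij}\alpha_{ij}$ along a path is
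\[
\Hol(\alpha)=\sum_{k\ge0}\int_{s_1<\dots<s_k}\alpha(s_k)\cdots\alpha(s_1).
\]

Our paths will depend on a parameter $\tau\to0^+$. Put $\|\alpha\|=\sum\int|\alpha_{ij}|$; all forms below have $\|\alpha\|=O(|\log\tau|)$. Write $X\approx Y$ if each $\hbar$-coefficient of $X-Y$ stays in a fixed finite-dimensional space of operators and is $O(\tau|\log\tau|^r)$ for some $r$.

The coefficient in $\Hol(\alpha)$ of a word of length $k$ in the $t_{ij}$ is at most $|\kappa/\hbar|^k\|\alpha\|^k$ in absolute value. Replacing one factor at a time, we get
\begin{equation}\label{small}
\|\alpha-\beta\|=O(\tau)\quad\Longrightarrow\quad\Hol(\alpha)\approx\Hol(\beta).
\end{equation}
The same bound shows that $\approx$ is preserved by composing with such holonomies. It is also preserved by composing or tensoring with operators independent of $\tau$, and on such operators it is equality.

\section{\bf Coproducts from rows of points}

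\subsection{The coproduct $\Delta_x$}
Fix real numbers $x=(x_1<\dots<x_n)$. On the configurations formed by the two rows $x$ and $x+w$, the KZ form restricts to
\[
\omega(w)=\kappa\sum_{i,j}t_{ij'}\,d\log(w+x_j-x_i).
\]
Put $T_0=\sum_it_{ii'}$ and $T_\infty=\sum_{i,j}t_{ij'}$. By Lemma \ref{l:t}(c) and (d),
\begin{align}
\omega&=\kappa T_0\,d\log w+O(1)\,dw\quad(w\to0), & T_0\Delta_0&=0,\label{E0}\\
\omega&=\kappa T_\infty\,d\log w+O(|w|^{-2})\,dw\quad(w\to\infty), & p^{\ot2}T_\infty&=0.\label{Einf}
\end{align}
Let $J_x(s,R)$ be the holonomy of $\omega$ along the imaginary axis from $\ii s$ to $\ii R$. We define $\Delta_x:C_n\to C_n\ot C_n$ by
\begin{equation}\label{Dx}
\Delta_x\,p=p^{\ot2}\Big(1+\sum_{k\ge1}\kappa^k\sum_{\mathbf i,\mathbf j:\ i_1\ne j_1}c_x(\mathbf i,\mathbf j)\;t_{i_kj_k'}\cdots t_{i_1j_1'}\Big)\Delta_0 .
\end{equation}
Here $\mathbf i,\mathbf j\in\{1,\dots,n\}^k$ and, with $\lambda_r(u)=d\log(x_{j_r}-x_{i_r}+\ii u)$,
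\begin{equation}\label{weights}
c_x(\mathbf i,\mathbf j)=\int_{0<u_1<\dots<u_k}\lambda_1(u_1)\wedge\dots\wedge\lambda_{k-1}(u_{k-1})\wedge\Big(\lambda_k(u_k)-\frac{du_k}{1+u_k}\Big).
\end{equation}
The right side of \eqref{Dx} factors through $p$ by Lemma \ref{l:t}(a).

\begin{lemma}\label{l:conv}
The integrals \eqref{weights} converge absolutely. If $0<s\le\tau$ and $R\ge\tau^{-1}$, then $p^{\ot2}J_x(s,R)\Delta_0\approx\Delta_x\,p$.
\end{lemma}

\begin{proof}
Expand $p^{\ot2}J_x(s,R)\Delta_0$ in iterated integrals. Subtracting $du_k/(1+u_k)$ from the last form in every term changes nothing, since $p^{\ot2}T_\infty=0$. The terms with $i_1=j_1$ then vanish by Lemma \ref{l:t}(c). We obtain \eqref{Dx} with the integrals restricted to $s<u_1$, $u_k<R$.

For $k=1$ the integrand is $O((1+u)^{-2})$. For $k\geq2$ its first factor is $O(1/(1+u_1))$, its last is $O(1/(u_k(1+u_k)))$, and the others are at most $1/u_r$. Integrating out the middle variables leaves at most a constant times
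\[
\frac{\log^{k-2}(u_k/u_1)}{(1+u_1)\,u_k(1+u_k)}\,du_1\,du_k .
\]
This is integrable. The regions $u_1<s$ and $u_k>R$ contribute $O(s|\log s|^{k-1})$ and $O(R^{-1}\log^{k-1}R)$.
\end{proof}

By Lemma \ref{l:t}(b), $\varepsilon$ is a counit for $\Delta_x$.

\subsection{The hexagon}
\begin{proposition}\label{p:hex}
$\Delta_x$ is coassociative.
\end{proposition}

\begin{proof}
Take the three rows $x$, $x+\ii u$ and $x+\ii(u+v)$, with $u,v>0$. On this quadrant the KZ form is
\[
\omega^{12}(\ii u)+\omega^{23}(\ii v)+\omega^{13}(\ii(u+v)),
\]
where superscripts indicate rows. Put $D=(\Delta_0\ot1)\Delta_0=(1\ot\Delta_0)\Delta_0$ and
\[
A_0=(\tau^2,\tau),\qquad A_1=(\tau^2,\tau^{-2}),\qquad A_2=(\tau^{-1},\tau^{-2}).
\]
Let $B_0,B_1,B_2$ be the mirror images of these points under $u\leftrightarrow v$. By flatness, the polygonal paths $A_0A_1A_2B_2$ and $A_0B_0B_1B_2$ have the same holonomy. We compose it with $D$ on the right and $p^{\ot3}$ on the left.

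On $A_0B_0$ the sum $u+v$ is constant and $u,v\le\tau$. By \eqref{small} and \eqref{E0} we may replace the form by $\kappa(T_0^{12}d\log u+T_0^{23}d\log v)$, which annihilates the image of $D$. On $A_2B_2$ the sum $u+v$ is constant and $u,v\ge\tau^{-1}$. By \eqref{Einf} we may replace the form by one that $p^{\ot3}$ annihilates. So these two sides can be omitted.

On $A_0A_1$, replacing $u+v$ by $v$ changes the form by $O(\tau^2\int_\tau^\infty dv/v^2)=O(\tau)$ in norm. By Lemma \ref{l:t}(b), $(\omega^{13}+\omega^{23})(\Delta_0\ot1)=(\Delta_0\ot1)\omega$. On $A_1A_2$ the term $\omega^{13}$ has norm $O(\tau^{-1}/\tau^{-2})=O(\tau)$ and can be dropped. So, up to $\approx$, the path $A_0A_1A_2$ gives
\[
\Big(p^{\ot2}J_x(\tau^2,\tau^{-1})\Delta_0\ot p\Big)\,J_x(\tau,\tau^{-2})\,\Delta_0\approx(\Delta_x\ot1)\Delta_x\,p,
\]
where we applied Lemma \ref{l:conv} twice. In the same way $B_0B_1B_2$ gives $(1\ot\Delta_x)\Delta_x\,p$. Neither result depends on $\tau$, so they are equal.
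\end{proof}

\subsection{The rectangle}
The set of real rows $x_1<\dots<x_n$ is convex. Let $P_{yx}$ be the KZ holonomy inside it from $x$ to $y$. It acts on $C_n$, and $P_{zy}P_{yx}=P_{zx}$.

\begin{proposition}\label{p:rect}
$(P_{yx}\ot P_{yx})\Delta_x=\Delta_yP_{yx}$.
\end{proposition}

\begin{proof}
Let $x(s)$, $0\le s\le1$, be the segment from $x$ to $y$. Take the two rows $x(s)$ and $x(s)+\ii u$, with $\tau\le u\le\tau^{-1}$. The sides $s=0$ and $s=1$ of this rectangle have holonomies $J_x$ and $J_y$, both taken at $(\tau,\tau^{-1})$.

On the side $u=\tau^{-1}$ the terms that join different rows have norm $O(\tau)$, so the holonomy is $\approx P_{yx}\ot P_{yx}$. On the side $u=\tau$ the terms with $t_{ii'}$ vanish, and up to norm $O(\tau)$ the form is
\[
\alpha=\kappa\sum_{i<j}(t_{ij}+t_{ij'}+t_{i'j}+t_{i'j'})\,d\log(x_j(s)-x_i(s)).
\]
By Lemma \ref{l:t}(b), $\Hol(\alpha)\Delta_0=\Delta_0P_{yx}$. Flatness now gives $(P_{yx}\ot P_{yx})J_x\Delta_0\approx J_y\Delta_0P_{yx}$. Apply $p^{\ot2}$ and Lemma \ref{l:conv}.
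\end{proof}

We use the maps $P_{yx}$ to identify all the coalgebras $(C_n[[\hbar]],\Delta_x)$, and call the result $(\cC_n,\Delta)$.

For a subset $I\subset\{1,\dots,n\}$, let $f_I$ apply $\varepsilon$ to the factors of $M^{\ot n}$ outside $I$. By Lemma \ref{l:t}(b), $f_It_{ij}=t_{ij}f_I$ if $i,j\in I$, and $f_It_{ij}=0$ otherwise. So $f_I$ turns any KZ holonomy into the holonomy of the points that remain. By Lemma \ref{l:conv}, it induces a morphism of coalgebras
\[
f_I:\cC_n\longrightarrow\cC_{\#I}.
\]
These morphisms compose as the forgetful maps of configurations do.

\subsection{The half-annulus}
\begin{proposition}\label{p:ann}
On $\cC_3$ one has $(f_{12}\ot f_{23})\Delta=(f_{12}\ot f_{23})\Delta^{\op}$.
\end{proposition}

\begin{proof}
Fix $x=(x_1<x_2<x_3)$. Exchanging the two rows fixes $\Delta_0$ and turns $\omega(w)$ into $\omega(-w)$. So Lemma \ref{l:conv} computes $\Delta_x^{\op}$ if the positive imaginary axis is replaced by the negative one. After applying $f_{12}\ot f_{23}$, both sides of the claim are thus approximated by
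\[
p^{\ot2}\,\Hol(\omega')\,(1\ot\Delta_0\ot1),\qquad \omega'=\kappa\sum_{i\le2\le j}t_{ij'}\,d\log(w+x_j-x_i),
\]
along the segments from $\pm\ii\tau$ to $\pm\ii\tau^{-1}$ respectively.

The poles $w=x_i-x_j$ of $\omega'$ are real and nonpositive. So $\omega'$ is holomorphic, hence flat, on the half-annulus $\tau\le|w|\le\tau^{-1}$, $\operatorname{Re}w\ge0$. Its boundary consists of the two segments and two half-circles. Up to norm $O(\tau)$, the form on the small half-circle is $\kappa t_{22'}\,d\log w$, which annihilates the image of $1\ot\Delta_0\ot1$. On the large one it is $\kappa\sum t_{ij'}\,d\log w$, which $p^{\ot2}$ annihilates. So the half-circles can be omitted, and the two sides agree.
\end{proof}

\section{\bf An explicit formula for quantization}

\subsection{The Hopf algebra}
Let $H=\cC_2$ and $\sigma=(f_{12}\ot f_{23})\Delta:\cC_3\to H\ot H$. Modulo $\hbar$, the map $\sigma$ is the isomorphism \eqref{ident}, so it is invertible.

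\begin{theorem}\label{t:hopf}
The product $m=f_{13}\,\sigma^{-1}$ makes the coalgebra $H$ into a Hopf algebra, which reduces to $U\fg$ modulo $\hbar$.
\end{theorem}

\begin{proof}
Let $\Delta^{(k)}$ be the iterated coproduct with $k$ outputs. As the $f_I$ are coalgebra morphisms,
\begin{align*}
\Delta_{H\ot H}\,\sigma&=(f_{12}\ot f_{23}\ot f_{12}\ot f_{23})(1\ot\Delta^{\op}\ot1)\Delta^{(3)},\\
(\sigma\ot\sigma)\Delta&=(f_{12}\ot f_{23}\ot f_{12}\ot f_{23})(1\ot\Delta\ot1)\Delta^{(3)}.
\end{align*}
These agree by Proposition \ref{p:ann} with its two outputs exchanged. So $\sigma$ is a coalgebra morphism, and hence so is $m$.

By definition $m(f_{12}\ot f_{23})\Delta=f_{13}$. Composing with $f_{ijk}:\cC_4\to\cC_3$ gives
\[
m(f_{ij}\ot f_{jk})\Delta=f_{ik}\qquad(1\le i<j<k\le4).
\]
Therefore $\sigma'=(f_{12}\ot f_{23}\ot f_{34})\Delta^{(3)}$ satisfies
\[
m(m\ot1)\sigma'=f_{14}=m(1\ot m)\sigma'.
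\]
Modulo $\hbar$, the map $\sigma'$ is \eqref{ident}. So it is invertible, and $m$ is associative.

Modulo $\hbar$, $m$ sends $g_1^{-1}g_2\ot g_2^{-1}g_3$ to $g_1^{-1}g_3$, so it is the product of $U$. All $t_{ij}$ annihilate $1\ot\dots\ot1$, so $1\in H$ is group-like and idempotent. Left and right multiplication by $1$ are then idempotent operators congruent to the identity, so they equal the identity. Finally, the identity of $H$ is invertible for convolution because it is so modulo $\hbar$. Its inverse is the antipode.
\end{proof}

\subsection{The formula}
Realize $\cC_2$ at $x=(0,1)$ and $\cC_3$ at $x=(0,1,2)$, and use \eqref{ident}. For two points the holonomy is $P_{yx}=\big(\frac{y_2-y_1}{x_2-x_1}\big)^{\kappa t}$. So on $H=(\odot\fg)[[\hbar]]$ we have
\begin{equation}\label{formula}
\boxed{\ \Delta=\Delta_{(0,1)},\qquad m=2^{-\kappa t}f_{13}\sum_{k\ge0}\Big(1-(f_{12}\ot f_{23})\Delta_{(0,1,2)}\Big)^k\ }
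\end{equation}
where the $f_I$ now only apply counits.

\begin{proof}[Proof of Theorem \ref{main}{\rm (i)}]
The unit, counit, coproduct and antipode of $U$ are graph operators of degree zero. The product of $U$ is a graph operator of type $(1,1)$, by the Campbell--Hausdorff formula. By Lemma \ref{l:comp}, the map \eqref{ident} and its inverse are given by graph operators, and by Lemma \ref{l:t}(e) so is $t$. All of these have rational coefficients. Each $\hbar$ in \eqref{formula} comes with one $t$, that is, with one cobracket.

Since $t$ has identity type, the types of the operators in \eqref{formula} can be read off modulo $\hbar$. They are $a\mapsto(a,a)$ for $\Delta$, the identity for $\sigma$, and $(a,b)\mapsto a+b$ for $m$. So $m$ and $\Delta$ are polydifferential, with weights of the stated form. They satisfy the axioms by Theorem \ref{t:hopf} and Lemma \ref{l:faith}.

It remains to find $Q_1$. By skew-symmetry, a graph of degree one vanishes if two of its edges meet the same white vertex. So the symbols of $Q_1$ are multiples of $[a,b]$ and $\delta(a)$. The first is $\frac12[a,b]$, because $m$ is the product of $U$ modulo $\hbar$.

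For the second, $c_{(0,1)}(1,2)=-c_{(0,1)}(2,1)=\pi\ii/2$, so
\[
\Delta\,p=p^{\ot2}\big(1+\tfrac\hbar4(t_{12'}-t_{21'})\big)\Delta_0+O(\hbar^2).
\]
For $y\in\fg$ we have $t(1\ot y)=-\delta(y)$ and $p(1\ot y)=y=-p(y\ot1)$. So on $1\ot y$, the operators $p^{\ot2}t_{12'}\Delta_0$ and $p^{\ot2}t_{21'}\Delta_0$ give $\delta(y)$ and $-\delta(y)$. Hence $\Delta(y)=y\ot1+1\ot y+\frac\hbar2\delta(y)+O(\hbar^2)$.
\end{proof}

\section{\bf Real and rational weights}

We now correct the weights one degree at a time, by an automorphism of $\widehat{\LB}$ followed by a change of variables. The strategy is that of Drinfeld's rationality proof for associators \cite{Dr2}. That quantizations form a torsor under automorphisms of a prop was shown by Enriquez and Etingof \cite{EE}. We use neither result.

\subsection{Two elementary facts}\label{s:facts}
The first is the quasi-classical limit \cite{Dr1}. Let $R$ be a commutative $\C$-algebra, and let $(m,\Delta)$ be a bialgebra structure on $\odot V\ot R[h]/(h^3)$ which is standard modulo $h$. Then $(m-m^{\op})/h$ and $(\Delta-\Delta^{\op})/h$, taken modulo $h$, are the operators with symbols $\tilde\mu(a,b)$ and $\tilde\delta(a)$ for a Lie bialgebra structure $(\tilde\mu,\tilde\delta)$ on $V\ot R$. This results from skew-symmetrizing the axioms in orders $h$ and $h^2$.

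The second is the characteristic zero case of Lazard's lemma \cite{La}. For a polynomial $\gamma$ on a vector space, put $d\gamma(a,b)=\gamma(a+b)-\gamma(a)-\gamma(b)$. Call a polynomial $\phi(a,b)$ a \emph{cocycle} if
\[
\phi(a,b)+\phi(a+b,c)=\phi(b,c)+\phi(a,b+c).
\]

\begin{lemma}\label{l:laz}
Let $\phi$ be a symmetric cocycle without constant term, and let $\phi_q$ be its part of degree $q$. Then $\phi=d(L\phi)$, where
\[
L\phi(a)=\sum_{q\ge2}\frac{\phi_q(a,a)}{2^q-2}.
\]
\end{lemma}

\begin{proof}
Setting $b=0$ gives $\phi(a,0)=\phi(0,c)$, so $\phi_1=0$. The addition $(a,s)+(b,s')=(a+b,\,s+s'+\phi_q(a,b))$ is associative and commutative. Computing $(a,0)+(b,0)+(a,0)+(b,0)$ in two ways gives
\[
2\phi_q(a,b)+\phi_q(a+b,a+b)=\phi_q(a,a)+\phi_q(b,b)+2^q\phi_q(a,b).\qedhere
\]
\end{proof}

\subsection{The recursion}
Let $\K$ be $\R$ or $\Q$, and let $\pr:\C\to\K$ be $\K$-linear with $\pr(1)=1$. For $\K=\R$ we take the real part. We apply $\pr$ to the coefficients of graphs.

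\begin{proposition}\label{p:desc}
Let $Q$ be a universal quantization over $\C$, let $n\ge2$, and suppose that $Q_k$ is defined over $\K$ for $k<n$. Then formulae \eqref{theta}--\eqref{step} give a universal quantization $Q'$ with $Q'_k=Q_k$ for $k<n$ and $Q'_n=\pr\,Q_n$.
\end{proposition}

\begin{proof}
Since $2n>n+1$, the axioms in degrees $n$ and $n+1$ are affine-linear equations for $(Q_n,Q_{n+1})$, with coefficients in $\K$. So $(\pr\,Q_n,\pr\,Q_{n+1})$ solves them too, and the differences $Z_k=Q_k-\pr\,Q_k$ solve the homogeneous equations. This says that, for every $\fg$,
\[
Q_0+h(Q_1+\eta Z_n)+h^2(Q_2+\eta Z_{n+1})
\]
is a bialgebra structure over $\C[h,\eta]/(h^3,\eta^2)$.

{\sc Step 1: the skew-symmetric part.} Write $Z_n=(Z_m,Z_\Delta)$. By \S\ref{s:facts}, the symbols of $Z_m-Z_m^{\op}$ and $Z_\Delta-Z_\Delta^{\op}$ are operations $\mu'$ and $\delta'$ such that $(\mu+\eta\mu',\delta+\eta\delta')$ is a Lie bialgebra structure. This holds for every $\fg$. By Lemma \ref{l:faith},
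\begin{equation}\label{theta}
\vartheta(\mu)=\mu',\qquad\vartheta(\delta)=\delta'
\end{equation}
defines a derivation of $\LB\ot\C$. It raises the degree by $n-1\geq1$, so $e^{-\vartheta}$ is an automorphism of the completed prop, and $e^{-\vartheta}Q$ is a universal quantization. It agrees with $Q$ below degree $n$, and its part of degree $n$ is
\[
Q_n-\vartheta Q_1=\pr\,Q_n+(\phi,\psi),\qquad \phi=\tfrac12(Z_m+Z_m^{\op}),\quad\psi=\tfrac12(Z_\Delta+Z_\Delta^{\op}).
\]

{\sc Step 2: the symmetric part.} View $\odot\fg$ as functions on $\fg^*$, so that the symbols of $\phi$ and $\psi$ are polynomials $\phi(a,b;\xi)$ and $\psi(a;\xi,\zeta)$. They have positive degree in the inputs and in the outputs, since a graph of positive degree has both. Write $d',L'$ for $d,L$ in the variables from $\fg$, and $d'',L''$ for the same operations in the variables from $\fg^*$.

The pair $(\phi,\psi)$ solves the homogeneous equations of degree $n$. Evaluated on exponentials, these say that $\phi$ is a cocycle in $(a,b)$, that $\psi$ is a cocycle in $(\xi,\zeta)$, and that
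\[
d''\phi+d'\psi=0.
\]
By Lemma \ref{l:laz}, $\phi=d'L'\phi$. Hence $d'(\psi+d''L'\phi)=0$, so $\psi+d''L'\phi$ is linear in $a$. As $L'\phi$ has no linear part, this sum is the part $\psi_{\mathrm{lin}}$ of $\psi$ that is linear in $a$. Put
\begin{equation}\label{gamma}
\gamma=-L'\phi+L''\psi_{\mathrm{lin}}.
\end{equation}
This is the symbol of an element of $\DLB(1,1)$ of degree $n$, since $L'$ and $L''$ merge two white vertices and rescale. By Lemma \ref{l:laz} again, $d'\gamma=-\phi$ and $d''\gamma=\psi$.

For $g=1+\gamma$ let $g\cdot(m,\Delta)=\big(g\,m\,(g^{-1}\ot g^{-1}),\ (g\ot g)\,\Delta\,g^{-1}\big)$. This operation preserves the axioms, changes nothing below degree $n$, and adds $(d'\gamma,-d''\gamma)=-(\phi,\psi)$ in degree $n$. So we may take
\begin{equation}\label{step}
Q'=(1+\gamma)\cdot e^{-\vartheta}Q.\qedhere
\end{equation}
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}{\rm (ii)} and {\rm (iii)}]
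Start from \eqref{formula}, whose parts $Q_0$ and $Q_1$ are rational, and apply Proposition \ref{p:desc} for $n=2,3,\dots$. The part of degree $n$ is final after the $n$-th step, so the limit is a universal quantization over $\K$. For $\K=\R$ we have $Z_n=\ii\operatorname{Im}Q_n$, and all the other operations in \eqref{theta}--\eqref{step} have rational coefficients. So no choices are made, and the weights have the stated form.
\end{proof}

\begin{corollary}
The real quantization of Theorem \ref{main}{\rm (ii)} is an explicit morphism of props
\[
\Assb\longrightarrow\DLB\longrightarrow\DLB{}^{\circlearrowright}.
\]
It quantizes every real graded Lie bialgebra, of finite or infinite dimension.
\end{corollary}

\end{document}
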